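\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Recognizing Lefschetz fibrations]{Recognizing Lefschetz fibrations and generating sets\\ of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Mod(S_g)$ denote the mapping class group of a closed oriented surface of genus $g$. A genus-$g$ Lefschetz fibration over the sphere is encoded by a factorization of the identity of $\Mod(S_g)$ into positive Dehn twists, up to Hurwitz moves and conjugation. In this paper, we prove that for each $g\geq 2$, no algorithm decides whether two such factorizations are equivalent. This answers a question of Auroux. Furthermore, when $g$ is even, the problem remains undecidable for hyperelliptic fibrations whose total spaces are simply connected and pairwise homeomorphic. The proofs use finitely generated subgroups of the liftable mapping class groups of regular covers whose deck groups may or may not be trivial. As another application of this method, we show that for each $g\geq2$, no algorithm decides whether a finite set of mapping classes generates $\Mod(S_g)$.
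\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ denote a closed oriented surface of genus $g$, with mapping class group $\Mod(S_g)$, and let $T_c$ denote the right-handed Dehn twist about an essential simple closed curve $c$. A \textit{positive factorization} is a sequence $P=(\tau_1,\dots,\tau_N)$ of such twists with $\tau_1\cdots\tau_N=1$. The twisting curves are its \textit{vanishing cycles}, and the $\tau_i$ generate its \textit{monodromy group} $\Mon(P)$. We write $PQ$ for a concatenation and $P^f$ for $(f\tau_1f^{-1},\dots,f\tau_Nf^{-1})$. A \textit{Hurwitz move} replaces two adjacent factors $(\tau,\tau')$ by $(\tau\tau'\tau^{-1},\tau)$, or does the reverse. We write $P\sim Q$ if $P$ and $Q$ are related by Hurwitz moves, and we call them \textit{equivalent} if $P\sim Q^f$ for some $f\in\Mod(S_g)$. For $g\geq2$, the equivalence classes correspond to the isomorphism classes of relatively minimal genus-$g$ Lefschetz fibrations over $S^2$ \cite{Ka,Ma}.

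In genus one, a theorem of Moishezon and Livn\'e \cite{Mo1} says that the length of $P$ determines its class. In genus two, Siebert and Tian \cite{ST} showed that fibrations with irreducible fibers and transitive monodromy are holomorphic. Auroux \cite{Au1,Au2} classified fibrations up to stabilization by fiber sums, and he asked in \cite{Au3} whether equivalence itself is decidable. Liberman and Teicher \cite{LT} proved that Hurwitz equivalence is undecidable for tuples of arbitrary elements of braid groups, but their factors are not twists. It is also known that every finitely presented group is the fundamental group of a Lefschetz fibration \cite{ABKP,Ko2}, with a genus that depends on the presentation. As far as we know, Auroux's question has remained open in every fixed genus $g\geq 2$.

Let $\iota$ be a hyperelliptic involution, and let $\Hy_g$ be its centralizer in $\Mod(S_g)$. Mapping classes are given to an algorithm as words in the Lickorish generators. In Section~\ref{sec:hurwitz}, we prove our main result.

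\begin{theorem*}\label{A}
For each $g\geq2$, there is a positive factorization $P_*$ with factors in $\Hy_g$ for which no algorithm solves the following problem: given a positive factorization $P$ of the same length with factors in $\Hy_g$, decide whether $P$ is equivalent to $P_*$. The same is true for the relation $P\sim P_*$.
\end{theorem*}

\noindent Thus, the isomorphism problem for genus-$g$ Lefschetz fibrations over $S^2$ is decidable for $g=1$ and for no larger $g$. The next result shows that the difficulty does not come from the fundamental group of the total space.

\begin{theorem*}\label{B}
For even $g\geq2$, Theorem~\ref{A} holds for a computable family of factorizations whose total spaces are simply connected and pairwise homeomorphic.
\end{theorem*}

\noindent Our examples are fiber sums with reducible fibers. They say nothing about Lefschetz pencils or about fibrations with irreducible fibers, and we do not know whether the total spaces in Theorem~\ref{B} are diffeomorphic.

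Mihailova \cite{Mih} showed that the membership problem is undecidable in a direct product of two nonabelian free groups, and Miller \cite{Mil} showed the same for the generation problem. The first result passes to every group containing such a product, and hence to $\Mod(S_g)$ for $g\geq2$ (see \cite{Br} for stronger results in large genus). The second does not pass to overgroups automatically. In Sections~\ref{sec:gen} and~\ref{sec:two}, we establish the following.

\begin{theorem*}\label{C}
For each $g\geq2$, no algorithm decides whether a finite subset of $\Mod(S_g)$ generates $\Mod(S_g)$, and no algorithm decides whether it generates a subgroup of finite index. For $g=2$, this holds even for sets of Dehn twists.
\end{theorem*}

Our method comes from the work of Dey, Dhanwani, Patil, and Rajeevsarathy \cite{DDPR} on the standard cyclic covers of $S_g$. They treat the liftable mapping class group as a stabilizer, and they generate it by the Lickorish twists that lift together with a few more elements. They prove that it is maximal for covers of prime degree by recovering the missing twist from the braid relation. In genus two, they descend to the sphere. We carry out these steps with the cyclic deck group replaced by a finitely presented group $G_w$ whose triviality is undecidable. We write down finitely many elements that lift to the $G_w$-cover. When $G_w$ is trivial, these elements yield the missing twists by way of Mihailova's fiber product. When $G_w$ is infinite, the cover certifies that they do not.

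Several other ideas are borrowed. The groups $G_w$ come from the Adian--Rabin construction, in the small cancellation form used by Schupp \cite{Sc,LS}. Twisted fiber sums of the fibrations of Matsumoto, Cadavid, and Korkmaz \cite{Ma,Ca,Ko1} were used in \cite{OS,Ko1} to vary the fundamental group. Moishezon \cite{Mo2} distinguished factorizations by the group of the complement of a branch curve, and our invariant is of this kind.

\section{A family of deck groups}\label{sec:groups}

Let $X$ be a surface and $\phi:\pi_1(X)\to G$ an epimorphism. We write $[\phi]$ for the class of $\phi$ modulo conjugation in $G$. The stabilizer of $[\phi]$ in $\Mod(X)$ lies in the liftable mapping class group of the regular cover with deck group $G$ defined by $\phi$. It contains $T_c$ whenever $\phi(c)=1$.

By the Novikov--Boone theorem, there is a finitely presented group $U$ with unsolvable word problem. We may assume that $U$ contains a nonabelian free group, and that its generators $\kappa_1,\dots,\kappa_s$ are nontrivial. Throughout, $w$ denotes a word in these generators, and ``$w=1$'' means equality in $U$.

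\begin{theorem}\label{thm:groups}
For each $d\geq3$, there is a finitely presented perfect group $G=\langle \xi,\eta\rangle$ in which
$$\xi^2=\eta^d=(\xi\eta\xi\eta^{-1})^{101}=1,$$
and an algorithm that assigns to each $w$ two words $u_w,v_w$ in $\xi,\eta$, with the following property. The group $G_w=G/\langle\!\langle u_w,v_w\rangle\!\rangle$ is trivial if $w=1$, and it contains a nonabelian free group if $w\neq1$.
\end{theorem}

\begin{proof}
Let $\Phi=U*\langle\xi\mid\xi^2\rangle*\langle\eta\mid\eta^d\rangle$, $p=\xi\eta$, and $q=\xi\eta^{-1}$. Let $I_i=\{100i+1,\dots,100i+100\}$. With products taken in increasing order of $j$, define
$$\rho_0=(pq)^{101},\qquad \rho_i=\kappa_i^{-1}\prod_{j\in I_i}p^jq\quad(1\leq i\leq s),\qquad \rho_i=e^{-1}\prod_{j\in I_i}p^jvp^{-j}v^{-1}\quad(s<i\leq s+4),$$
where $(e,v)=(\xi,\kappa_1),(\eta,\kappa_1),(\xi,w),(\eta,w)$ for $i=s+1,\dots,s+4$, respectively. Set $G=\Phi/\langle\!\langle\rho_0,\dots,\rho_{s+2}\rangle\!\rangle$. This group is generated by $\xi$ and $\eta$, which are products of commutators, so it is perfect. Let $u_w$ and $v_w$ be $\rho_{s+3}$ and $\rho_{s+4}$, rewritten in $\xi$ and $\eta$ by means of $\rho_1,\dots,\rho_s$. If $w=1$, they kill $\xi$ and $\eta$.

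Suppose that $w\neq1$. We check that the symmetrized closure of $\rho_0,\dots,\rho_{s+4}$ satisfies $C'(1/6)$ over the free product $\Phi$. Call a maximal subword $\eta^\epsilon\xi\eta^\epsilon\cdots\xi\eta^\epsilon$ with $\epsilon=\pm1$ a \textit{run}. Its \textit{size} is the number of syllables $\eta^\epsilon$, and it is \textit{long} if its size exceeds $100$. For $i\geq1$, the sizes of the long runs of $\rho_i$ are the elements of $I_i$ in increasing order, each occurring once if $i\leq s$ and twice if $i>s$. Among three cyclically consecutive long runs, two adjacent ones have different sizes. This ordered pair of sizes determines the relator, its orientation, and the position in it. Hence a piece of $\rho_i$ contains at most two complete long runs. It therefore has fewer than $2000i$ syllables, while $\rho_i$ has more than $20000i$.

The relator $\rho_0$ has $404$ syllables, and its inverse is one of its cyclic conjugates. Its pieces have at most $10$ syllables, since no other relator contains four successive $\eta$-syllables with alternating signs. Thus $C'(1/6)$ holds. By \cite[Chapter V, \S9]{LS}, this condition implies that each free factor of $\Phi$ embeds in the quotient. In particular, $U$ embeds in $G_w$.
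\end{proof}

\section{Generating $\Mod(S_g)$ for $g\geq3$}\label{sec:gen}

In this section we take $d=3$, and we prove the following theorem. It implies Theorem~\ref{C} for $g\geq3$.

\begin{theorem}\label{thm:gen}
For $g\geq3$, there is an algorithm that assigns to each $w$ a finite set $\mathbb{S}_w\subset\Mod(S_g)$ which generates $\Mod(S_g)$ if $w=1$, and generates a subgroup of infinite index if $w\neq1$.
\end{theorem}

Let $D$ be a disk with $g$ holes in a row, and view $S_g$ as its double $D^+\cup D^-$, oriented as $D^+$. Let $b_i$ be the boundary of the $i$th hole. Let $a_i$ be the double of an arc running straight down from this hole to the outer boundary, and let $c_i$ be the double of the segment joining holes $i$ and $i+1$. The twists about the $a_i,b_i,c_i$ are the Lickorish generators of $\Mod(S_g)$ \cite[Chapter 4]{FM}. For $f\in\Mod(D)$, let $f^{\pm}$ act as $f$ on $D^{\pm}$ and as the identity on the other half.

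Let $e_1,e_2\subset D$ be round curves enclosing the holes $\{1,2\}$ and $\{2,3\}$, respectively. In $\Mod(D)$, set
$$f_1=T_{e_1}T_{b_1}^{-1},\qquad f_2=T_{e_2}T_{b_3}^{-1},\qquad F=\langle f_1,f_2\rangle.$$
Let $D'$ be obtained from $D$ by filling the second hole with a disk centered at $o$. On $D'$, the maps $f_1$ and $f_2$ push $o$ along loops $\ell_1$ and $\ell_3$ around the first and third holes. Complete these to a basis $\{\ell_i:i\neq2\}$ of $\pi_1(D',o)$ consisting of loops around the holes. Define
$$\phi_w:\pi_1(S_g)\to\pi_1(D')\to G_w,$$
where the first map is induced by folding $S_g$ onto $D\subset D'$. The second sends $\ell_1$ to $\xi$, $\ell_3$ to $\eta$, and the other $\ell_i$ to $1$. For a word $r$ in $\xi,\eta$, let $f_r\in F$ be the product of the $f_i^{\pm1}$ that pushes $o$ along $r(\ell_1,\ell_3)$. The map $r\mapsto f_r$ is an anti-homomorphism from the free group on $\xi,\eta$ onto $F$.

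\begin{lemma}\label{lem:lift}
With the notation above, we have:
\begin{enumerate}[(i)]
\item the Lickorish generators other than $T_{b_1}$ and $T_{b_3}$ fix $[\phi_w]$, as do $f_1^+f_1^-$ and $f_2^+f_2^-$, and
\item $f_r^+$ fixes $[\phi_w]$ if and only if $r=1$ in $G_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lickorish curves other than $b_1$ and $b_3$ lie in $\ker\phi_w$. The fold intertwines $f_i^+f_i^-$ with $f_i$, which is isotopic to the identity on $D'$. This proves (i).

For (ii), put the base point on the outer boundary of $D$. Collapsing $b_2$ to a point yields the double $S'$ of $D'$, with the two copies $o^{\pm}$ of $o$ identified. The fundamental group of this space is $\pi_1(S')*\langle\zeta\rangle$, where $\zeta$ runs to $o^+$ in the upper half and returns from $o^-$ along the mirror arc. The map $\phi_w$ factors through this group and kills $\zeta$. Now $f_r^+$ induces a push of $o^+$. So it fixes $\pi_1(S')$ elementwise, and it sends $\zeta$ to an element whose image in $G_w$ is conjugate to $r^{\pm1}$. The assertion follows.
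\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:gen})]
Fix a finite presentation of $G$ on $\xi,\eta$. Let $\mathbb{S}_w$ consist of the elements in Lemma~\ref{lem:lift}(i) and the elements $f_r^+$, where $r$ is $u_w$, $v_w$, or a relator of this presentation. By Lemma~\ref{lem:lift}, the group $\langle\mathbb{S}_w\rangle$ fixes $[\phi_w]$, and the orbit of $[\phi_w]$ has at least $|G_w|$ elements. So $\langle\mathbb{S}_w\rangle$ has infinite index if $w\neq1$.

Suppose that $w=1$. Conjugation by $f_i^+f_i^-$ sends $f^+$ to $(f_iff_i^{-1})^+$, so $\{f\in F:f^+\in\langle\mathbb{S}_w\rangle\}$ is a normal subgroup of $F$. It contains $f_r$ for every relator $r$ of the trivial group $G_w$, so it is all of $F$. Since $e_1\subset D^+$ is disjoint from $b_1$ and $c_1$, the braid relation gives
$$f_1^+T_{c_1}(f_1^+)^{-1}=T_{b_1}^{-1}T_{c_1}T_{b_1}=T_{c_1}T_{b_1}T_{c_1}^{-1}.$$
Hence $T_{b_1}\in\langle\mathbb{S}_w\rangle$. The same computation with $f_2^+$ and $c_2$ gives $T_{b_3}\in\langle\mathbb{S}_w\rangle$.
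\end{proof}

\section{Lifting positive factorizations}\label{sec:lift}

From now on, we fix $g\geq2$ and set $m=g+1$. Let $\alpha_1,\dots,\alpha_{2m-1}$ be the standard chain of $\iota$-invariant curves in $S_g$, and let $S_{0,2m}$ be the quotient sphere, punctured at the branch points. We need the following facts from Birman--Hilden theory \cite{BH,FM}. The assignment $\sigma_i\mapsto T_{\alpha_i}$ defines an epimorphism from the braid group $\mathcal{B}_{2m}$ onto $\Hy_g$. It sends $\sigma_1\cdots\sigma_{2m-1}\sigma_{2m-1}\cdots\sigma_1$ to $\iota$, and $\Hy_g/\langle\iota\rangle\cong\Mod(S_{0,2m})$. We denote a braid and its image by the same symbol.

\subsection{The action of $\Hy_g$ on covers of the sphere}

For a group $Y$, the group $\mathcal{B}_{2m}$ acts on $Y^{2m}$ from the left, with $\sigma_i$ replacing $(y_i,y_{i+1})$ by $(y_iy_{i+1}y_i^{-1},y_i)$. This action commutes with simultaneous conjugation. A tuple $y$ with product $1$ records the values of a homomorphism $\pi_1(S_{0,2m})\to Y$ on the standard meridians. The induced action on the conjugacy classes $[y]$ of such tuples factors through $\Mod(S_{0,2m})$, so $\Hy_g$ acts on these classes.

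\begin{definition}
Let $y$ be a tuple with product $1$, and let $\beta\in\mathcal{B}_{2m}$. The curve $\beta(\alpha_m)$ is \textit{balanced} for $[y]$ if the entries $m$ and $m+1$ of $\beta^{-1}y$ are equal. A positive factorization is \textit{adapted} to $[y]$ if its factors lie in $\Hy_g$ and fix $[y]$, and its nonseparating vanishing cycles are balanced for $[y]$.
\end{definition}

The curve $\beta(\alpha_m)$ projects to an arc between two punctures. It is balanced when the meridians at the two ends, joined along the arc, have the same image in $Y$. So this condition depends only on the curve and on $[y]$. It holds precisely when the braid $\beta\sigma_m\beta^{-1}$ fixes $y$. The following lemma is immediate.

\begin{lemma}\label{lem:adapted}
Suppose that $P$ is adapted to $[y]$. Then so is every $Q\sim P$, and $P^f$ is adapted to $f[y]$ for every $f\in\Hy_g$.
\end{lemma}

We fix the following notation. Let $L=\langle\sigma_1,\dots,\sigma_{m-1}\rangle$ and $t=\sigma_m$. Set
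$$c_L=\sigma_1\cdots\sigma_{m-1},\quad \bar c_L=\sigma_{m-1}\cdots\sigma_1,\quad c_R=\sigma_{m+1}\cdots\sigma_{2m-1},\quad \bar c_R=\sigma_{2m-1}\cdots\sigma_{m+1}.$$
The full twists on the two halves are $\theta_L=c_L^m=\bar c_L^{\,m}$ and $\theta_R=c_R^m=\bar c_R^{\,m}$. Let $c=c_Lc_R$, $A=\bar c_Lc_L$, and $B=c_R\bar c_R$. We will use the standard identities
\begin{equation}\label{eq:small}
A^{-1}\theta_L=(\sigma_1\cdots\sigma_{m-2})^{m-1},\qquad B^{-1}\theta_R=(\sigma_{m+2}\cdots\sigma_{2m-1})^{m-1}.
\end{equation}
For $0\leq j<m$, define
$$A_j=c^jAc^{-j},\qquad B_j=c^jBc^{-j},\qquad t_j=c^jtc^{-j},\qquad t_j'=\theta_Lt_j\theta_L^{-1}.$$
The $A_j$ lie in $L$, and the $B_j$ commute with $L$. Since $c^m$ commutes with $A$ and $B$, we may read the subscripts of $A_j$ and $B_j$ modulo $m$.

\begin{lemma}\label{lem:identities}
The following identities hold in $\Hy_g$:
\begin{enumerate}[(i)]
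\item $t_jt_j'=\iota A_j^{-1}B_j^{-1}$ for $0\leq j<m$, and
\item $A_{m-1}\cdots A_0=\theta_L^2$ and $B_{m-1}\cdots B_0=\theta_R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\iota=c_L\,tBt\,\bar c_L$, and $\iota$ is central, so $AtBt=\iota$. Hence $B^{-1}A^{-1}=\iota\,tAtA^{-1}$. By \eqref{eq:small}, the element $A^{-1}\theta_L$ commutes with $t$, so $AtA^{-1}=\theta_Lt\theta_L^{-1}$. Conjugating by $c^j$ gives (i).

For (ii), we expand
$$\theta_L=(Ac_L^{-1})^m=A_0A_{-1}\cdots A_{1-m}\,\theta_L^{-1},\qquad \theta_R=(c_R^{-1}B)^m=B_{-1}\cdots B_{-m}\,\theta_R^{-1}.$$
Since $\theta_L$ commutes with the $A_j$, the first product may be permuted cyclically.
\end{proof}

Write a tuple in $Y^{2m}$ as $y=(y_L,y_R)$ with $y_L,y_R\in Y^m$. The braids $c_L$ and $c_R$ act on the respective halves by the same operator $\varrho$. If $u=(u_1,\dots,u_m)$ has product $z$, then
\begin{equation}\label{eq:shift}
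\varrho u=(zu_mz^{-1},u_1,\dots,u_{m-1}),\qquad \varrho^{-1}u=(u_2,\dots,u_m,z^{-1}u_1z),\qquad\varrho^mu=zuz^{-1}.
\end{equation}

\begin{lemma}\label{lem:action}
Let $y=(y_L,y_R)$ have product $1$.
\begin{enumerate}[(i)]
\item If $y_L=(u_1,\dots,u_m)$ has product $1$, then $A_jy_L=u_jy_Lu_j^{-1}$, where $u_0=u_m$. If also $y_R=\varrho y_L$, then $B_jy_R=u_jy_Ru_j^{-1}$.
\item For $h\in L$, the curves of the twists $ht_jh^{-1}$, $0\leq j<m$, are all balanced for $[y]$ if and only if $y_R=\varrho^{1-m}h^{-1}y_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $m$-tuples with product $1$, the operator $\varrho$ is a cyclic shift. The braids $\bar c_L$ and $\bar c_R$ send $(u_1,\dots,u_m)$ to $(u_1u_2u_1^{-1},\dots,u_1u_mu_1^{-1},u_1)$. So $A$ conjugates such a tuple by its last entry, and $B$ conjugates it by its first entry. Conjugating by $c^j$ gives (i).

The $j$th curve in (ii) is balanced when the last entry of $\varrho^{-j}h^{-1}y_L$ equals the first entry of $\varrho^{-j}y_R$. By \eqref{eq:shift}, as $j$ runs from $0$ to $m-1$, these are the successive entries of $\varrho^{1-m}h^{-1}y_L$ and of $y_R$.
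\end{proof}

\subsection{A liftable positive factorization}

We call a tuple $\lambda=(x_1,\dots,x_m)$ \textit{admissible} if its product is $1$ and, when $g$ is odd, $x_1^2=x_2^2=x_3^2=1$. The relations in the next proof are variants of those in \cite{Ma,Ca,Ko1} (see also \cite{Al} for genus three), and we do not claim that they are new. What we need is to know the covers to which their factors lift.

\begin{proposition}\label{prop:W}
There is a positive factorization $W$, depending only on $g$, which contains all the $t_j$ and $t_j'$ as well as a separating twist, and which is adapted to $[(\lambda,\varrho\lambda)]$ for every admissible $\lambda$.
\end{proposition}

\begin{proof}
Let $\Lambda=(\lambda,\varrho\lambda)$. By \eqref{eq:shift}, the braids $\theta_L$ and $\theta_R$ fix $\Lambda$. By Lemma~\ref{lem:action}(ii), the curves of the $t_j$ and $t_j'$ are balanced for $[\Lambda]$. Lemma~\ref{lem:identities} gives
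\begin{equation}\label{eq:rel}
(A_0^{-1}B_0^{-1})\cdots(A_{m-1}^{-1}B_{m-1}^{-1})(\theta_L\theta_R)^2=1,
\end{equation}
where $\theta_L\theta_R$ commutes with every bracket. We will use the chain relation \cite[Chapter 4]{FM}: for a chain of even length $n$, the $(2n+2)$nd power of the product of its twists is the twist about the separating curve that bounds a neighborhood of the chain.

\textit{Case 1: $g$ is even.} Here $\theta_L^2$ and $\theta_R^2$ are separating twists. By \eqref{eq:rel} and Lemma~\ref{lem:identities}(i), we have
$$t_0t_0'\cdots t_{m-1}t_{m-1}'\,\theta_L^2\theta_R^2=\iota.$$
We take $W$ to be this sequence of twists, repeated twice.

\textit{Case 2: $g$ is odd.} Set $V_k=(A_k^{-1}\theta_L)(B_k^{-1}\theta_R)$. By Lemma~\ref{lem:action}(i), $V_k$ conjugates $\Lambda$ by $x_k^{-1}$, so it fixes $[\Lambda]$. By \eqref{eq:small} and the chain relation, $(A_k^{-1}\theta_L)^2$ and $(B_k^{-1}\theta_R)^2$ are separating twists, and their product is $V_k^2$. Each of them conjugates one half of $\Lambda$ by $x_k^{-2}$, so both fix $\Lambda$ when $k\in\{1,2,3\}$.

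Fix $j$, and permute the brackets in \eqref{eq:rel} cyclically so that the $j$th comes first. Choose two indices $k,l\in\{1,2,3\}\setminus\{j\}$, with $k$ appearing before $l$. Absorb one copy of $\theta_L\theta_R$ into each of these two brackets, and apply Lemma~\ref{lem:identities}(i) to the other $m-2$. Since $m-2$ is even, the copies of $\iota$ cancel. We obtain $X_1V_kX_2V_lX_3=1$, where the $X_i$ are products of the twists $t_n,t_n'$, and $X_1$ begins with $t_jt_j'$.

Moving $V_k$ and $V_l$ to the right conjugates the twists that they pass. This gives $XV_kV_l=1$, where $X$ begins with $t_jt_j'$ and is a product of twists about balanced curves. Since $V_kV_lX=1$ as well, we have
$$X\,V_k^2\,V_l^2\,(V_l^{-1}XV_l)=XV_k(V_kV_lX)V_l=1.$$
The left side is a positive factorization adapted to $[\Lambda]$. We take $W$ to be the concatenation of these factorizations for $0\leq j<m$.
\end{proof}

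\subsection{Generating the monodromy group}

We now choose an admissible tuple $\lambda=(x_1,\dots,x_m)$ that generates the group $G$ of Theorem~\ref{thm:groups}.

If $g$ is even, we take $d=m$ and $x_j=\eta^j(\xi\eta\xi\eta^{-1})\eta^{-j}$. The product of these elements is $\eta(\xi\eta\xi)^m\eta^{-m-1}=1$. They generate the same subgroup as the elements $\xi\eta^j\xi\eta^{-j}$. This subgroup is normalized by $\eta$ and by $\xi$, and the quotient by it is abelian, so it is all of the perfect group $G$. We note that
\begin{equation}\label{eq:even}
x_j^{101}=1\quad\text{and}\quad\varrho^{-i}\lambda=\eta^i\lambda\eta^{-i}\qquad(g\text{ even}).
\end{equation}
If $g$ is odd, we take $d=3$ and $x_j=\eta^j\xi\eta^{-j}$ for $j=1,2,3$. We set $x_4=(x_1x_2x_3)^{-1}$ and $x_j=1$ for $j>4$. These elements generate the normal closure of $\xi$, which is again $G$.

Let $F_m$ be the free group on letters $\mathsf{x}_1,\dots,\mathsf{x}_m$, mapped onto $G$ by $\mathsf{x}_j\mapsto x_j$. Fix a finite set $\mathcal{R}$ of normal generators for the kernel. Let $\Pi=\langle A_1,\dots,A_m\rangle<L$, and let $r\mapsto\hat r$ be the anti-homomorphism from $F_m$ onto $\Pi$ that sends $\mathsf{x}_j$ to $A_j$. By Lemma~\ref{lem:action}(i), for every $m$-tuple $u$ with product $1$ we have
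\begin{equation}\label{eq:hat}
\hat r\,u=r(u)\,u\,r(u)^{-1}.
\end{equation}
Since $G$ is perfect, we may fix preimages $\tilde\xi,\tilde\eta\in[F_m,F_m]$ of $\xi,\eta$. Substituting these, we regard $u_w$ and $v_w$ as elements of $[F_m,F_m]$. Thus $\hat u_w,\hat v_w\in[\Pi,\Pi]$.

Let $E\subset L$ be the finite set consisting of $1$, the elements $\hat r$ for $r\in\mathcal{R}$, and, when $g$ is even, the elements
$$h_i=k^{-i}c_L^{-i}\quad(1\leq i<m),\qquad\text{where }k=\widehat{\tilde\eta}\in[\Pi,\Pi].$$
By \eqref{eq:even} and \eqref{eq:hat}, every element of $E$ fixes $\lambda$. Fix an order on $E$, and define
$$Q_w=\Big(\prod_{h\in E}W^h\Big)W^{\hat u_w}W^{\hat v_w},\qquad P_w=Q_w\,W^{\hat u_w}W^{\hat v_w}.$$
Let $H_w=\Mon(P_w)=\Mon(Q_w)$ and $E_w=E\cup\{\hat u_w,\hat v_w\}$. The data $W$, $E$, $\tilde\xi$, and $\tilde\eta$ do not depend on $w$. Hence $P_w$ is computable from $w$, and its length does not depend on $w$. Let $\Lambda_w$ be the image of $(\lambda,\varrho\lambda)$ in $G_w^{2m}$, and let $Z_2(Y)$ denote the second term of the upper central series of a group $Y$.

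\begin{theorem}\label{thm:monodromy}
The factorizations $P_w$ have the following properties.
\begin{enumerate}[(i)]
\item $P_w$ is adapted to $[\Lambda_w]$.
\item If $w=1$, then $H_w$ contains the image of $[\Pi,\Pi]$.
\item Let $y$ be a tuple with product $1$ that generates a group $Y$, and suppose that all the nonseparating vanishing cycles of $P_w$ are balanced for $[y]$. Then $y_L$ generates $Y$ and is fixed by $E_w$, and $x_j\mapsto y_j$ defines an epimorphism $G_w\to Y/Z_2(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Every element of $E_w$ fixes $\Lambda_w$. So (i) follows from Proposition~\ref{prop:W} and Lemma~\ref{lem:adapted}.

For (ii), let $K$ be the group of elements of $\Pi$ whose images lie in $H_w$. By Lemma~\ref{lem:identities}(i), the group $H_w$ contains $D_j=\iota A_jB_j$ and $hD_jh^{-1}$ for all $h\in E_w$. Conjugation by $D_j$ acts on the image of $L$ as conjugation by $A_j$, so $K\lhd\Pi$. Moreover,
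$$D_j^{-1}hD_jh^{-1}=A_j^{-1}hA_jh^{-1}\in H_w.$$
Hence $\hat r$ is central in $\Pi/K$ for each $r\in\mathcal{R}\cup\{u_w,v_w\}$. If $w=1$, these words normally generate $F_m$, so $\Pi/K$ is abelian.

For (iii), we apply Lemma~\ref{lem:action}(ii) to $h$ and to $h\theta_L$, for each $h\in E_w$. The case $h=1$ gives $y_R=\varrho^{1-m}y_L$, so $y_L$ generates $Y$. The other cases then show that $y_L$ is fixed by $\theta_L$ and by $E_w$. By \eqref{eq:shift}, the product $z$ of $y_L$ is central in $Y$. The image of $y_L$ in $Y/\langle z\rangle$ has product $1$. So by \eqref{eq:hat}, the element $r(y_L)$ is central in $Y/\langle z\rangle$ for each $r\in\mathcal{R}\cup\{u_w,v_w\}$. Thus $r(y_L)\in Z_2(Y)$ for every defining relator $r$ of $G_w$.
\end{proof}

\section{Recognizing Lefschetz fibrations}\label{sec:hurwitz}

\subsection{The Hurwitz problem}

We use the subscript $*$ when $w$ is the empty word. Since the word problem in $U$ is unsolvable, Theorem~\ref{A} is a consequence of the following.

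\begin{theorem}[Main theorem]\label{thm:main}
Let $g\geq2$. If $w=1$, then $P_w\sim P_*$. If $w\neq1$, then $P_w$ is not equivalent to $P_*$.
\end{theorem}

\noindent We need two lemmas. The first is well known (see \cite{Au1}).

\begin{lemma}\label{lem:blocks}
For positive factorizations $P$ and $Q$, we have $PQ\sim QP$, and $PQ\sim PQ^f$ for every $f\in\Mon(P)$.
\end{lemma}

\begin{proof}
A factor $\tau$ can cross the block $Q$ in two ways. If $\tau$ is kept fixed, we get $\tau Q\sim Q^\tau\tau$. If $Q$ is kept fixed, then $\tau$ is conjugated by the product of $Q$, which is trivial, so $\tau Q\sim Q\tau$. Thus $Q$ can be moved to any position in $P$, and it can be conjugated there by any factor of $P$ or its inverse.
\end{proof}

\begin{lemma}\label{lem:iota}
Let $P$ be a nonempty positive factorization, and let $f\in\Mod(S_g)$. If $\Mon(P)$ and $\Mon(P^f)$ both lie in $\Hy_g$, then $f\in\Hy_g$.
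\end{lemma}

\begin{proof}
Both $\iota$ and $\iota'=f^{-1}\iota f$ commute with the factors of $P$, so $\iota\iota'$ fixes every vanishing cycle of $P$. By a theorem of Smith \cite{Sm}, no essential simple closed curve is invariant under $\Mon(P)$. Hence the vanishing cycles fill $S_g$, and $\iota\iota'$ has finite order. Both involutions act on $H_1(S_g,\Z)$ as $-I$, so $\iota\iota'$ lies in the Torelli group, which is torsion-free \cite[Chapter 6]{FM}. Therefore $\iota'=\iota$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
Suppose that $w=1$. By Theorem~\ref{thm:monodromy}(ii), both $\Mon(Q_w)$ and $\Mon(Q_*)$ contain $\hat u_w$, $\hat v_w$, $\hat u_*$, and $\hat v_*$. By Lemma~\ref{lem:blocks}, we have
$$P_w=Q_wW^{\hat u_w}W^{\hat v_w}\sim Q_wW^{\hat u_*}W^{\hat v_*}\sim Q_*W^{\hat u_w}W^{\hat v_w}\sim Q_*W^{\hat u_*}W^{\hat v_*}=P_*,$$
where the middle step only reorders blocks.

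Now suppose that $P_w\sim P_*^f$ for some $f\in\Mod(S_g)$. Hurwitz moves preserve the monodromy group, so $f\in\Hy_g$ by Lemma~\ref{lem:iota}. By Theorem~\ref{thm:monodromy}(i) and Lemma~\ref{lem:adapted}, the factorization $P_*$ is adapted to $f^{-1}[\Lambda_w]$. This is the class of a tuple that generates $G_w$. Theorem~\ref{thm:monodromy}(iii), applied to $P_*$, shows that $G_w/Z_2(G_w)$ is a quotient of the trivial group $G_*$. So $G_w$ is nilpotent, and $w=1$ by Theorem~\ref{thm:groups}.
\end{proof}

\subsection{The total spaces}

Let $M_w$ be the total space of the Lefschetz fibration defined by $P_w$. The next result, together with Theorem~\ref{thm:main}, proves Theorem~\ref{B}.

\begin{proposition}\label{prop:total}
If $g$ is even, then the manifolds $M_w$ are simply connected and pairwise homeomorphic.
\end{proposition}

\begin{proof}
Let $N$ be the normal closure in $\pi_1(S_g)$ of the nonseparating vanishing cycles of $P_w$. The group $\pi_1(M_w)$ is a quotient of $\pi_1(S_g)/N$ \cite[Chapter 8]{GS}. We view $\pi_1(S_g)$ as a subgroup of index two in the orbifold group
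$$O=\langle y_1,\dots,y_{2m}\mid y_1^2,\dots,y_{2m}^2,\ y_1\cdots y_{2m}\rangle.$$
Each nonseparating vanishing cycle is represented by the product of the two meridians at the ends of its arc. Conjugation by either meridian inverts this product, so $N\lhd O$.

In $Y=O/N$, the two meridians become equal. So these vanishing cycles are balanced for the tuple $y=(y_i)$, and Theorem~\ref{thm:monodromy}(iii) applies. We have $y_j^2=1$, while $x_j^{101}=1$ by \eqref{eq:even}. Hence $Y/Z_2(Y)$ is trivial, and $Y$ is nilpotent. The braid $h_1\in E$ fixes $y_L$. Since $\Pi$ consists of pure braids, $h_1$ permutes the first $m$ strands cyclically. So $y_1,\dots,y_m$ are conjugate in $Y$. A nilpotent group generated by conjugate elements is cyclic. Thus $|Y|\leq2$, which gives $N=\pi_1(S_g)$.

Each $M_w$ is a fiber sum of the same number of copies of the fibration defined by $W$. So the Euler characteristic does not depend on $w$, and by Novikov additivity, neither does the signature. A component of a reducible fiber has self-intersection $-1$, so the intersection form is odd. The fiber class is nonzero and has square zero, so the form is indefinite. Hence the forms are all isomorphic, and the assertion follows from Freedman's classification of simply connected closed smooth $4$-manifolds up to homeomorphism \cite{Fr}.
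\end{proof}

\begin{corollary}
For each even $g\geq2$, there are infinitely many pairwise non-isomorphic hyperelliptic Lefschetz fibrations of genus $g$ over $S^2$ whose total spaces are simply connected and pairwise homeomorphic.
\end{corollary}

\begin{proof}
The word problem in $\Mod(S_g)$ is solvable, so the factorizations equivalent to a given one can be enumerated. Suppose that the $P_w$ formed finitely many classes. We could then find the class of any $P_w$ by enumerating these classes in parallel, which contradicts Theorem~\ref{thm:main}.
\end{proof}

\section{Generating $\Mod(S_2)$}\label{sec:two}

The construction in Section~\ref{sec:gen} needs three holes, so it is not available in genus two. However, $\Hy_2=\Mod(S_2)$, and $H_w$ is generated by the Dehn twists in $P_w$. So the following theorem completes the proof of Theorem~\ref{C}.

\begin{theorem}\label{thm:two}
Let $g\geq2$ be even. If $w=1$, then $H_w=\Hy_g$. If $w\neq1$, then $H_w$ has infinite index in $\Hy_g$.
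\end{theorem}

\begin{proof}
Suppose that $w\neq1$. By Theorem~\ref{thm:monodromy}(i), the group $H_w$ fixes $[\Lambda_w]$. By \eqref{eq:hat}, the element $\hat r$ conjugates the left half of $\Lambda_w$ by the image of $r$ in $G_w$, and it fixes the right half. Each half generates $G_w$, so $\hat r$ fixes $[\Lambda_w]$ if and only if this image is central. Since $G_w$ contains a nonabelian free group, its center has infinite index. Hence the orbit of $[\Lambda_w]$ under $\Hy_g$ is infinite.

Suppose that $w=1$. By Theorem~\ref{thm:monodromy}(ii), we have $k\in H_w$. Since $h_ith_i^{-1}\in H_w$, it follows that $c_L^{-i}tc_L^{\,i}\in H_w$ for $0\leq i<m$. The braid relation gives
$$c_L^{-1}tc_L=\sigma_{m-1}^{-1}t\sigma_{m-1}=t\sigma_{m-1}t^{-1}.$$
Conjugating this identity by $c_L^{-i}$, we see that $\sigma_{m-1-i}=c_L^{-i}\sigma_{m-1}c_L^{\,i}$ lies in $H_w$ for $0\leq i\leq m-2$. In particular, $c_L\in H_w$, and so $c_R^{\,j}tc_R^{-j}=c_L^{-j}t_jc_L^{\,j}\in H_w$ for $0\leq j<m$. Similarly, we have
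$$c_Rtc_R^{-1}=\sigma_{m+1}t\sigma_{m+1}^{-1}=t^{-1}\sigma_{m+1}t.$$
Conjugating by $c_R^{\,j}$ shows that $\sigma_{m+1+j}\in H_w$ for $0\leq j\leq m-2$. Thus $H_w$ contains every $\sigma_i$.
\end{proof}

\begin{corollary}
No algorithm decides whether the monodromy group of a genus-two Lefschetz fibration over $S^2$ is all of $\Mod(S_2)$, even when the total space is simply connected.
\end{corollary}

\end{document}
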